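\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\mc{\mathcal}
\def\ms{\mathsf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Prescribed homological torsion at the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed hyperbolic $3$--manifold has a finite cover of volume at most $(6\pi+o(1))\log q$ whose first homology has $\Z/q$ as a direct factor. The same holds for finite abelian groups of order $q$ and rank $o(\log q)$, and the constant $6\pi$ is optimal. It follows that torsion can grow in a cofinal tower at the rate predicted by Bergeron--Venkatesh, L\^e and L\"uck, with the torsion group prescribed up to a subexponential factor.
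\end{abstract}

\maketitle

\section{Introduction}

Sun \cite{SunT} proved that any finite abelian group is a direct factor in the first homology of some finite cover of any closed hyperbolic $3$--manifold. Chu and Groves \cite{CG} extended this to cusped and mixed manifolds. Both proofs end with a separability argument, and neither bounds the size of the cover.

There is a limit to how small such a cover can be. L\^e \cite{Le} showed that finite covers $M_i$ of a closed hyperbolic $3$--manifold, with injectivity radius tending to infinity, satisfy
\begin{equation}\label{e:Le}
\limsup_{i\to\infty}\frac{\log|\Tor H_1(M_i;\Z)|}{\vol(M_i)}\le\frac1{6\pi}.
\end{equation}
Conjectures of Bergeron--Venkatesh \cite{BV}, L\^e and L\"uck predict equality in suitable towers. We show that this bound is attained even when the torsion is prescribed. Write $d(A)$ for the least number of generators of $A$.

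\begin{theorem}\label{t:main}
Let $M$ be a closed hyperbolic $3$--manifold and let $\epsilon>0$. There is a constant $C$ so that every nontrivial finite abelian group $A$ is a direct factor of $H_1(M';\Z)$ for a connected finite cover $M'\to M$ with
\[ \vol(M')\le(6\pi+\epsilon)\log|A|+C\,d(A). \]
\end{theorem}

By \eqref{e:Le}, no constant smaller than $6\pi$ works for all $M$. Together the two inequalities give the following.

\begin{theorem}\label{t:tower}
Let $M$ be a closed hyperbolic $3$--manifold, and let $A_i$ be nontrivial finite abelian groups with $d(A_i)/\log|A_i|\to0$. There are finite covers $M_i\to M$, with injectivity radius tending to infinity, so that $\Tor H_1(M_i;\Z)\cong A_i\oplus B_i$ and
\[ \frac{\log|A_i|}{\vol(M_i)}\to\frac1{6\pi},\qquad \frac{\log|B_i|}{\vol(M_i)}\to0. \]
After passing to a subsequence of the $A_i$, the $M_i$ can be chosen to form a cofinal tower.
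\end{theorem}

Taking $A_i=\Z/p^i$, we find for each prime $p$ a cofinal tower in which the $p$--primary torsion alone grows at the full rate. Taking the $A_i$ to have prime order, we find a cofinal tower in which, at each level, a single large prime accounts for the full rate.

Earlier, Bergeron and Venkatesh \cite{BV} obtained exponential growth with strongly acyclic coefficients, and Liu \cite{LiuS} obtained it with trivial coefficients in cyclic towers, which are not cofinal. Neither result prescribes the groups which occur.

Virtual retractions carry a form of \cref{t:main} to higher dimensions.

\begin{corollary}\label{c:high}
Let $N$ be a closed arithmetic hyperbolic $n$--manifold of simplest type, with $n>3$. The least degree of a cover of $N$ whose first homology has a given nontrivial finite abelian group $A$ as a direct factor lies between two positive constants times $\log|A|$.
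\end{corollary}

The proof of \cref{t:main} uses good pants and separability to build a single piece of bounded size, which is inserted into a long cyclic cover. All dependence on $A$ is then put into a choice of permutations. \cref{s:heights} collects facts about lattices. In \cref{s:dom} we prove a relative version of the virtual domination theorems of Sun \cite{SunD} and Liu--Sun \cite{LS}, following their idea of replacing $2$--handles by nearly geodesic surfaces. In \cref{s:slab} we use $L^2$--torsion to find a long slab whose cohomology has large height; this is where $6\pi$ enters. In \cref{s:model} we build a manifold whose covers realize a large class of sparse matrices, and in \cref{s:alg} we choose the matrix. \cref{s:proof} completes the proofs.

We remark that our covers need not be regular or congruence, so the results do not settle the conjecture of \cite{BV} for congruence towers. We do not treat manifolds with cusps.

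\section{Heights and quadratic forms}\label{s:heights}

The \emph{height} $\Ht(U)$ of a subspace $U\subset\Q^n$ is the covolume of $U\cap\Z^n$ in $U\otimes\R$. It is at least $1$.

\begin{lemma}\label{l:heights}
\begin{enumerate}
\item $\Ht(U^\perp)=\Ht(U)$ and $\Ht(U\cap U')\le\Ht(U)\Ht(U')$.
\item Forgetting coordinates does not increase height.
\item The solution space of a system of nonzero integer linear forms has height at most the product of their Euclidean norms.
\item The graph of a linear map $T\colon U\to\Q^m$ has height at least $\det(1+T^*T)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) see \cite[Chapter I]{Sch}. Items (2) and (3) follow by taking orthogonal complements. For (4), the integer points of the graph project into $U\cap\Z^n$, and the projection divides volume by $\det(1+T^*T)^{1/2}$.
\end{proof}

\begin{lemma}\label{l:reduce}
For $r\ge5$ there is $C_r$ so that for every nondegenerate indefinite real symmetric $r\times r$ matrix $\ms B$ there is $g\in GL_r(\Z)$ for which the entries of $g^T\ms Bg$ are at most $C_r|\det\ms B|^{1/r}$ in absolute value.
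\end{lemma}
\begin{proof}
After scaling, $\ms B$ is the Gram matrix of a covolume one lattice in $\R^{p,q}$. We must move this lattice by $SO(p,q)$ into a fixed compact set of lattices. Fix a nontrivial unipotent one-parameter subgroup $u_t$ of $SO(p,q)$. By Dani and Margulis \cite{DM}, there is a compact set which meets the $u_t$--orbit of every lattice, unless $u_t$ preserves a proper nonzero subspace spanned by lattice vectors.

The conjugates of $u_t$ generate $SO(p,q)^\circ$, which acts irreducibly. So for each of the countably many subspaces $W$ in question, the $g\in SO(p,q)^\circ$ for which $u_t$ preserves $gW$ form a proper analytic subset. Move the lattice by a $g$ outside all of these subsets, and then by $u_t$.
\end{proof}

The next result follows from \cite[Corollary 1.10.2]{Nik}, since every symmetric form on a finite abelian group has a quadratic refinement \cite{Wall}.

\begin{lemma}\label{l:Nik}
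Every nondegenerate symmetric form $J\times J\to\Q/\Z$ on a finite abelian group is the discriminant form on $\mc L^*/\mc L$ of a nondegenerate integral lattice $\mc L$ of rank at most $d(J)+8$.
\end{lemma}

\section{Relative domination}\label{s:dom}

In this section $M=\HH^3/\Gamma$ is closed and oriented, with a fixed spin structure. Let $S\subset M$ be a closed oriented embedded surface whose components are quasi-Fuchsian, with product neighborhood $S\times I$.

\begin{definition}
Let $Y$ be a compact connected oriented $3$--manifold which is identified with $S\times I$ near its boundary. We call $Y$ \emph{admissible} if the spin structure near $\partial Y$ extends over $Y$, and the map $H_1(\partial Y)\to H_1(M)$ factors through $H_1(Y)$.
\end{definition}

\begin{proposition}\label{p:dom}
If $Y$ is admissible, there is a compact connected $3$--manifold $\widehat Y$, also identified with $S\times I$ near its boundary, together with an immersion $\widehat Y\to M$ and a map $\widehat Y\to Y$, both of which agree with these identifications near the boundary.
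\end{proposition}

\subsection{Surfaces bounded by good curves}
A \emph{frame} is a triple $u=(p,t,n)$ of a point and two orthogonal unit vectors. Write $\bar u=(p,-t,-n)$, and let $FM$ be the frame bundle. For a frame in $\HH^3$, follow the ray in direction $n$ for distance $\rho$, and let $\mc K_\rho(u)$ be the open half-space beyond the perpendicular plane there.

A closed geodesic $c$ is \emph{$(R,\epsilon)$--good} if its complex length is within $\epsilon$ of $R$. We frame it by its tangent $t$ and a normal field $n$ which turns at a constant rate, through a total angle less than $\epsilon$. For a framed loop $c$, let $\hat c\in H_1(FM)$ be its class plus the class of a full turn in a fiber.

\begin{lemma}\label{l:KM}
Given $\delta>0$, the following holds for small $\epsilon$ and all sufficiently large even integers $R$. Let $c$ be a framed $(R,\epsilon)$--good geodesic with $\hat c=0$. Then $c$ bounds a map $\Sigma\to M$ of a compact connected oriented surface with one boundary component, with the following property. The images in $\HH^3$ of any two distinct boundary lines of $\widetilde\Sigma$ are joined by a segment of length at least $1/\delta$, which leaves each of them within angle $\delta$ of $n$.
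\end{lemma}
\begin{proof}
By the theorem of Liu and Markovic \cite{LM}, in the form of \cite[Corollary 2.7]{SunD} or \cite[Theorem 2.3]{LS}, the curve $c$ bounds an oriented surface made of $(R,\epsilon)$--good pants, glued with shears within $\epsilon/R$ of $1$, whose foot on $c$ is within $\epsilon/R$ of $n$. Give such a surface its \emph{perfect} metric, in which all cuffs have length $R$ and all shears are $1$.

We first make all essential arcs long. Let $\Pi$ be the pants adjacent to the boundary, and $c'$ an interior cuff of $\Pi$. Some closed surface of the same kind contains a copy of $\Pi$ \cite[Theorem 2.10]{LM}. By \cite{Sco}, we can pass to a finite cover to which this copy lifts and in which $c'$ has a collar of width $2/\delta$. Cut both surfaces along $c'$ and reglue crosswise. The shear conditions still hold. Do this for each interior cuff of $\Pi$, and let $\Sigma$ be the component containing $\Pi$. An orthogeodesic from $\partial\Sigma$ to itself now either crosses a wide collar or stays in $\Pi$. In both cases it has length at least $2/\delta$, if $R$ is large.

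Frame all cuffs by the slowly turning fields through the feet. By \cite[Theorem A.18]{KW}, for each $D$ the correspondence between framed cuffs in the perfect $\widetilde\Sigma$ and in $\HH^3$ changes the relative position of frames at distance at most $D$ by $O_D(\epsilon)$. (This statement is local, and we may continue $\widetilde\Sigma$ past its boundary by perfect pants.)

Divide the common perpendicular of two boundary lines of the perfect $\widetilde\Sigma$ into segments of length between $10$ and $20$. Each division point is a bounded distance from a cuff. Transporting its tangent vector by means of a nearby cuff frame gives an $O(\epsilon)$--pseudo-orbit of the geodesic flow of $\HH^3$. It begins within $O(\epsilon)$ of $n$ and ends within $O(\epsilon)$ of $-n$. The geodesic segment which shadows it is the one we want.
\end{proof}

Use cylindrical coordinates around a lift $\tilde c$, with $r$ the distance from $\tilde c$ and $\alpha$ the angle from $n$. Define
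\[ \mc V_\rho=\{\tanh r\cos\alpha>\tanh\rho\}. \]
This is the set of points which lie in $\mc K_\rho(u)$, where $u$ is the frame at the nearest point of $\tilde c$. The surfaces $\partial\mc V_1,\partial\mc V_2,\partial\mc V_3$ are a positive distance apart. For small $\epsilon$ we have $\mc K_4(u)\subset\mc V_3$ for every frame $u$ of $\tilde c$.

Fix $\delta$ so small that the frames $u,u'$ at the ends of a segment as in \cref{l:KM} satisfy $\mc K_4(u)\cup\mc K_4(u')=\HH^3$. Then
\begin{equation}\label{e:embed1}
(\HH^3\smallsetminus\mc V_3)/\langle c\rangle\ \text{ embeds in }\ O_\Sigma:=\HH^3/\pi_1\Sigma.
\end{equation}

\subsection{Proof of \cref{p:dom}}
Write $Y$ as the union of a connected manifold $W=(\partial Y\times I)\cup(1\text{--handles})$, of $2$--handles attached along disjoint curves $z_j\subset\partial W$, and of a $3$--handle.

\medskip\noindent\textbf{Step 1: the $1$--handles.}
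Start with the disjoint union of the quasi-Fuchsian covers of $M$ corresponding to the components of $\partial Y$. Let $J,J'\subset\HH^3$ be lifts of two disjoint embedded half-spaces far out in the ends. Fixed points of $[\Gamma,\Gamma]$ are dense in $\partial\HH^3$, so every coset $h[\Gamma,\Gamma]$ contains an element $g=g_1^khg_2^k$ which carries the complement of $J'$ into $J$. Shrink $J$ to this image, delete the two half-spaces, and glue by $g$. The result is a cover of $M$ with one more $1$--handle.

Repeating this, we get a convex cocompact cover $O\to M$ with a compact core identified with $W$, in which $\partial Y$ consists of lifts of $S$. By choosing the cosets, we make $H_1(W)\to H_1(M)$ factor through $H_1(Y)$. By twisting the identification along $1$--handles, we make the spin structures from $M$ and from $Y$ agree. Frame $z_j$ by its tangent and the outward normal of $W$. It bounds a disc in $Y$, and the spin structure splits $H_1(FM)$ as $H_1(M)\oplus\Z/2$. Hence $\hat z_j=0$.

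Choose disjoint regions $\mc U_j\subset O\smallsetminus\operatorname{int}W$, each the product of an annular neighborhood of $z_j$ with $[0,\infty)$. The next two steps take place inside each $\mc U_j$ separately, so we drop the index.

\medskip\noindent\textbf{Step 2: replacing $z$ by a good curve.}
On the conformal boundary, cover the curve parallel to $z$ by a cyclic chain of an even number of small round discs, only consecutive ones meeting. Replace every other disc by a minimal subdisc which still meets both neighbors; it is then tangent to both. After splitting some discs in two, we have a necklace $D_1,\dots,D_{4h}$ in which $D_{i-1}$ and $D_i$ are tangent at a point $\xi_i$. We take the discs so small that the half-spaces they bound are embedded and have their $1$--neighborhoods in $\mc U$.

Let $\gamma_i$ be the geodesic from $\xi_i$ to $\xi_{i+1}$, framed so that $\mc K_0$ of each of its frames is the half-space bounded by $D_i$. Putting $\xi_i$ at infinity shows that there are frames $u_i$, arbitrarily far out toward $\xi_i$, with $u_i$ as close as we like to $\gamma_{i-1}$ and $\bar u_i$ as close as we like to $\gamma_i$. By mixing of the frame flow, after moving the $u_i$ slightly, there is for each $i\le2h$ a framed geodesic segment $\sigma_i$ in $M$ from $u_i$ to $\bar u_{i+2h}$, of any prescribed large length.

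Delete from $O$ the half-space which lies ahead of each $u_i$, bounded by the plane perpendicular to its vector $t$. These half-spaces are embedded and disjoint, and each meets only the two adjacent half-spaces of the necklace. For each $i\le2h$ insert the region of $\HH^3$ between the planes perpendicular to a lift of $\sigma_i$ at its ends. We get a cover $O'\to M$ in which $\mc U$ has become a region $\mc U'$.

In $\mc U'$, each $\gamma_{i-1}$ is continued through a handle, along some $\sigma$ or its reverse $\bar\sigma$, by $\gamma_{i+2h}$. Since $2h+1$ is prime to $4h$, these segments form a single cycle. The jumps between them are as small as we like. So, with suitable lengths, the cycle is closely shadowed by a framed $(R,\epsilon)$--good geodesic $c$, where $R$ and $\epsilon$ are as in \cref{l:KM}.

Joining the truncated $\gamma_i$ by half-turns from $u_i$ to $\bar u_i$ gives a framed loop homotopic to $z$, as we see by pushing it out in direction $n$. Going out and back along a handle, in place of the two half-turns at its feet, changes the homology class by one full turn. There are $2h$ handles, so $\hat c=\hat z=0$. Also, $c$ is homologous to $z$ in $\mc U'$.

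We claim that
\begin{equation}\label{e:embed2}
\mc V_1/\langle c\rangle\ \text{ embeds in }\ \mc U'.
\end{equation}
The gluing planes divide the universal cover of $O'$ into convex tiles. Each tile carries \emph{model geodesics}: lifts of the $\gamma_i$, or else $\sigma_i$ and $\bar\sigma_i$. The half-spaces $\mc K_0$ of distinct model geodesics of one tile are disjoint.

Let $u$ be a frame on a lift of $c$. It is close to a model geodesic $\gamma$, so $\mc K_1(u)\subset\mc K_0(\gamma)$. The latter meets only the two walls of the tile which $\gamma$ crosses, and $\gamma$ crosses these nearly perpendicularly. Thus $\mc K_1(u)$ leaves the tile only if $u$ is within distance $2$ of such a wall. In that case $u$ is also close to the next model geodesic, and $\mc K_1(u)$ meets only these two tiles.

So in every tile that it meets, $\mc K_1(u)$ lies in the half-space of a model geodesic shadowed by our lift. If the sets $\mc V_1$ of two lifts meet, then the lifts shadow the same model geodesic, and so coincide. This proves \eqref{e:embed2}.

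\medskip\noindent\textbf{Step 3: the $2$--handles.}
Apply \cref{l:KM} to $c$. Cut $O'$ and $O_\Sigma$ along the annulus $\mc A=\partial\mc V_2/\langle c\rangle$. Discard $\mc V_2/\langle c\rangle$ from the first and $(\HH^3\smallsetminus\overline{\mc V_2})/\langle c\rangle$ from the second, and glue what remains. By \eqref{e:embed1} and \eqref{e:embed2}, the annulus has a collar of uniform width in both manifolds. So the result is complete, and is again a cover of $M$.

Both discarded regions retract onto $\mc A$. Hence $z$ is homologous to the core of $\mc A$ on one side, and this core is null-homologous on the other. So $z$ bounds a compact oriented embedded surface in the modified region $\mc U'$.

\medskip\noindent\textbf{Step 4: closing up.}
We now have a cover of $M$ with finitely generated fundamental group which contains $W^+=W\cup\bigcup_j(\Sigma_j\times I)$, where the $\Sigma_j$ are disjoint surfaces bounded by the $z_j$. Since $\Gamma$ is LERF \cite{Agol}, $W^+$ embeds in a finite cover \cite{Sco}. The complement of $W^+$ in this cover has two copies of $S$ in its boundary, and lies on opposite sides of them. Detach the complement from $W^+$ along these copies and glue them to each other. Let $\widehat Y$ be the component of the result which contains $W^+$.

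Map $\widehat Y$ to $Y$ by the identity on $W$, by pinching $\Sigma_j\times I$ onto the $j$th $2$--handle, and by sending the rest into the $3$--handle. \qed

\section{Slabs of large height}\label{s:slab}

Suppose that $S\subset M$ is dual to a primitive class. Let $B$ be $M$ cut along $S$, and let $Z_\ell$ be the \emph{slab} formed by $\ell$ consecutive copies of $B$ in the infinite cyclic cover. Give each component of $S$ a standard cell structure with one vertex.

Given a homomorphism $\Gamma\to G=Q\times\Z/m$ with $Q$ finite, let $V\subset\Q[G]$ be the submodule of vectors whose $\Z/m$--translates sum to zero. Let
\[ U_\ell\subset C^1(\partial Z_\ell;\Q[G]) \]
be the space of restrictions of $V$--valued cellular cocycles on $Z_\ell$. Heights are taken in the basis given by the edges of the $G$--cover.

\begin{proposition}\label{p:slab}
Let $M_0$ be a closed hyperbolic $3$--manifold and let $\epsilon>0$. There are an oriented finite cover $M$, a surface $S\subset M$ with quasi-Fuchsian components which is dual to a primitive class, and a constant $C$, so that for every $\ell$ there is a homomorphism $\pi_1M\to G=Q\times\Z/m$, with $m\ge2$, for which
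\[ \log\Ht(U_\ell)\ge|G|\left((1-\epsilon)\,\ell\,\frac{\vol(M)}{6\pi}-C\right). \]
\end{proposition}

\subsection{A nearly fibered class}
Write $v=\vol(M)/6\pi$. Let $x$ be the Thurston norm, $\det_\Gamma$ the Fuglede--Kadison determinant, and $\tau(\xi)(s)$ the full $L^2$--Alexander torsion \cite{DFL} of $\xi\in H^1(M;\R)$. The last is defined up to a power of $s$, so
\[ f(\xi)=\log\tau(\xi)(e)+\log\tau(\xi)(e^{-1}) \]
is well defined. It is multiplicative in finite covers. We use three facts:
\begin{enumerate}
\item $\log\tau(\xi)(1)=v$ \cite{LSch};
\item $f(r\xi)/r\to x(\xi)$ as $r\to\infty$ \cite{LiuD,FL};
\item if $\phi$ is fibered then $f(r\phi)=r\,x(\phi)$ for all large $r$ \cite{DFL}.
\end{enumerate}

The function $f$ is also convex. To see this, take disjoint essential null-homologous knots $k_1,k_2$. The chain complex of the exterior of $k_2$ relative to $k_1$ reduces to one square matrix, and $\tau(\xi)(e)$ is the determinant of its twist by $e^\xi$. The logarithm of this determinant is plurisubharmonic on $H^1(M;\mathbb C)$ by \cite{Brown}. It does not depend on the imaginary part of $\xi$, so it is convex. With (2), convexity gives
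\begin{equation}\label{e:Lip}
f(\xi+\eta)\le f(\xi)+x(\eta).
\end{equation}

\begin{lemma}\label{l:class}
There is a constant $c_0$ so that $M_0$ has oriented finite covers $M$ of arbitrarily large volume with a nonzero rational class $\xi$, on the boundary of a fibered cone, for which $f(\xi)\le x(\xi)+c_0$.
\end{lemma}
\begin{proof}
By \cite{Agol} we may assume that $M_0$ is oriented and has an integral fibered class $\phi$. Replace $\phi$ by a multiple so that $f(\phi)=x(\phi)$. This equality persists in all finite covers.

Let $\pi_1F$ be a closed quasi-Fuchsian subgroup \cite{KM}, and enlarge it to a quasi-convex subgroup $\pi_1F*\Z$. By \cite{Agol,HW}, some finite cover $M_1$ has a map to $F\vee S^1$ inducing a retraction onto this subgroup. Let $M$ be the $j$--fold cyclic cover of $M_1$ induced from $S^1$. It maps to a circle with $j$ copies of $F$ attached. Let $\theta$ be the pullback of the class which is $\phi|_F$ on the base copy and zero elsewhere. It is dual to a lift of a fixed surface in $M_1$, so $x(\theta)$ is bounded independently of $j$.

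The class $\phi-\theta$ vanishes on $\pi_1F$, so it is not fibered. Hence for some rational $\kappa\in(0,1]$ the class $\xi=\phi-\kappa\theta$ lies on the boundary of the fibered cone of $\phi$ \cite{Thu}. It is nonzero for large $j$. By \eqref{e:Lip}, $f(\xi)\le x(\phi)+x(\theta)\le x(\xi)+2x(\theta)$.
\end{proof}

Fix such an $M$ with $c_0\le\epsilon v$, and a primitive class $\phi$ in the open fibered cone. Write $\xi=\rho\psi$ with $\rho>0$ and $\psi$ primitive. Let $S$ be an incompressible norm-minimizing surface dual to $\psi$, with no null-homologous component. Since $\psi$ is not fibered, no component of $S$ is a fiber, so all components are quasi-Fuchsian. In particular $\phi$ is nonzero on each of them.

\subsection{The transfer matrix}
Label the edges of each component of $S$ by $x_1,\dots,x_{2g}$, so that the relator begins with $[x_1,x_2]$ and $\phi(x_1)\ne0$. The Fox derivative of the relator with respect to $x_2$ is $1-x_1$, up to multiplication by units. Call $x_3,\dots,x_{2g}$ the \emph{free edges}. There are $n=x(\psi)$ of them in all.

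Let $\Theta\subset S$ be the union of the edges other than the $x_2$. Relative to its two copies $\Theta^\pm$, the manifold $B$ is homotopy equivalent to a $2$--complex with no further vertices. Relative to the circles $x_1^\pm$, the coboundary of this complex is a matrix
\[ [\,D_-\mid D_+\mid D_\circ\,] \]
over $\Z\Gamma$. Its columns correspond to the $n$ free edges on each side and to $b$ interior edges. Since $\chi(B)=-n$, it has $n+b$ rows. Choose lifts of cells so that $\psi$ is $0$ on the entries of $D_-$ and $D_\circ$, and $1$ on those of $D_+$. Put
\[ D(s)=[\,D_-+sD_+\mid D_\circ\,],\qquad D_\infty=[\,D_+\mid D_\circ\,]. \]

The manifold $M$ is obtained from $B\cup(\Theta\times I)$ by adding a $2$--cell and a $3$--cell for each component of $S$. These pairs of cells, and the circles $x_1$, contribute only factors $\det(1-x_1)^{-1}$ to any torsion of $M$. As $\det_\Gamma(1-x_1)=1$, we may take
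\begin{equation}\label{e:tau}
\tau(\psi)(s)=\det{}_\Gamma D(s).
\end{equation}

\begin{lemma}\label{l:invert}
Let $Q$ be a finite quotient of $\Gamma$, and map $\Gamma$ to $\Z/m$ by $\phi$. For all large primes $m$, the matrices $D(0)$, $D_\infty$ and $1-x_1$ act invertibly with coefficients in $V$.
\end{lemma}
\begin{proof}
Let $F(s,t)$ be the determinant of $D(s)$ in the representation $\Q[Q]\otimes t^\phi$. It is a polynomial of degree at most $n|Q|$ in $s$. For $j>0$ the class $j\psi+\phi$ is fibered, so its Reidemeister torsion with coefficients $\Q[Q]$ has degree $|Q|\,x(j\psi+\phi)\ge jn|Q|$. The Laurent polynomial $F(t^j,t)$ therefore has at least this breadth. Letting $j\to\infty$, we see that the coefficients of $s^0$ and $s^{n|Q|}$ in $F$ are both nonzero. These are the determinants of $D(0)$ and $D_\infty$. For large $m$, neither they nor $\det(1-x_1)$ vanish at a primitive $m$th root of unity.
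\end{proof}

By L\"uck's approximation theorem and determinant bound \cite[Chapter 13]{Luck}, it follows that $D(0)$ and $D_\infty$ are injective on $\ell^2\Gamma^{n+b}$ and have $\det_\Gamma\ge1$.

The function $\log\det_\Gamma D(s)$ is subharmonic and depends only on $|s|$, so it is at least its value at $0$. The same applies to $\log\det_\Gamma D(s)-n\log|s|$ as a function of $1/s$. Evaluating these at $s=e^{-\rho}$ and $s=e^\rho$ respectively, we get $f(\xi)\ge n\rho+\log\det_\Gamma D_\infty$. Hence
\begin{equation}\label{e:lead}
\log\det{}_\Gamma D_\infty\le c_0\le\epsilon v.
\end{equation}
(Compare the study of leading coefficients in \cite{BFH,Duan}.)

Let $T$ consist of the first $n$ rows of $-D_\infty^{-1}D_-$, acting on $V^n$. Let $\mathbf T$ be the corresponding operator affiliated to the von Neumann algebra of $\Gamma$. It lies in the algebra of operators with finite logarithmic moment, on which $\det_\Gamma$ is multiplicative and respects block triangular forms \cite{HS}. So $\det_\Gamma D(s)=\det_\Gamma D_\infty\cdot\det_\Gamma(s-\mathbf T)$. Multiplying over the $\ell$th roots of unity, and using \eqref{e:tau} and \eqref{e:lead}, gives $\log\det_\Gamma(1-\mathbf T^\ell)\ge(1-\epsilon)\ell v$. Since $|1-X|^2\le2(1+|X|^2)$, we obtain
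\begin{equation}\label{e:L2}
\tfrac12\log\det{}_\Gamma(1+|\mathbf T^\ell|^2)\ge(1-\epsilon)\ell v-n.
\end{equation}

\subsection{Proof of \cref{p:slab}}
Since $1-x_1$ is invertible on $V$, a cocycle can be changed by a coboundary at any vertex so as to vanish on the edge $x_1$ there. Its value on $x_2$ is determined by its other values. So if we intersect $U_\ell$ with the coordinate subspace where the edges $x_1$ vanish, and then keep only the free edges, we get the graph of $T^\ell$. By \cref{l:heights},
\[ \log\Ht(U_\ell)\ge\tfrac12\log\det(1+|T^\ell|^2). \]

Fix $\ell$. Let $Q$ run through the quotients by a cofinal normal chain, and let $m\to\infty$ fast enough for \cref{l:invert}. We claim that the distribution of singular values of $T^\ell$, normalized by $\dim V$, converges weakly to that of $\mathbf T^\ell$.

If $D_\infty^{-1}$ is replaced by $\max(|D_\infty|^2,\eta)^{-1}D_\infty^*$, this follows from convergence of traces, because all operators are then uniformly bounded. The replacement changes $T^\ell$ and $\mathbf T^\ell$ by operators whose normalized rank is at most $\ell$ times the spectral mass of $|D_\infty|^2$ on $[0,\eta]$. The upper limit of this mass tends to $0$ with $\eta$, since $D_\infty$ is injective on $\ell^2$. This proves the claim.

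The function $\log(1+s^2)$ is continuous and nonnegative, so its integral is lower semicontinuous under weak convergence. As $\dim V/|G|\to1$, the proposition follows from \eqref{e:L2}, with $C=n+1$. \qed

\section{The manifold $N_\ell$}\label{s:model}

\begin{definition}
A \emph{marked group} with $k$ ports is a finitely generated abelian group $H$ with columns $\mu,\lambda\in H^k$, such that the $(\alpha,\beta)\in\Z^{2k}$ with $\alpha^T\mu+\beta^T\lambda=0$ span a Lagrangian subspace $\Lambda\subset\Q^{2k}$. Put $\Ht(H)=\Ht(\Lambda)$. For a symmetric integer matrix $E$, put
\[ H[E]=H/(\lambda-E\mu). \]
A \emph{free port} is the marked group $\Z$ with $\mu=1$ and $\lambda=0$.
\end{definition}

A symmetric integer matrix is \emph{even} if its diagonal entries are even, and \emph{$c$--sparse} if the absolute values in each row sum to at most $c$.

Keep $M$ and $S$ from \cref{p:slab}. In this section, constants may depend on $S$ but not on $\ell$ or $G$.

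\subsection{A link which records the height}
Let $Y_0$ be obtained from $S\times I$ by summing each component $S_i\times I$ with $S^1\times S^2$, and let $\tau_i$ be the new generator of the fundamental group. Let $L_0\subset Y_0$ be a link with a component representing $[\tau_i,y]$ for each edge $y$ of each $S_i$. Let $a$ be the number of components, and give each its Seifert framing.

Extend the given homomorphism to $\pi_1(Z_\ell\cup Y_0)\to G$ by sending every $\tau_i$ to the generator of $\Z/m$. Each component of $L_0$ has $|G|$ lifts to the $G$--cover. Let $X$ be the exterior of the lifted link, with meridians $\mu$ and longitudes $\lambda$.

For each $\Z/m$--orbit $e_1,\dots,e_m$ of lifted components, take the differences $e_j-e_{j+1}$ with $1\le j<m$. Let $\iota$ be the matrix having all these differences as columns. There are $k=a|Q|(m-1)$ of them. Define
\[ H=\bigl(H_1(X)\oplus\Z^k\bigr)\big/(\lambda-\iota\lambda'),\qquad \mu'=\iota^T\mu, \]
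where $\lambda'$ is the basis of $\Z^k$. Then $H[E]=H_1(X)/(\lambda-\iota E\iota^T\mu)$.

\begin{lemma}\label{l:record}
The triple $(H,\mu',\lambda')$ is a marked group, and $\Ht(H)\ge e^{-C|G|}\Ht(U_\ell)$.
\end{lemma}
\begin{proof}
The orthogonal complement of the space of relations is
\[ U'=\{(\iota^Tc(\mu),y): c\in H^1(X;\Q),\ c(\lambda)=\iota y\}. \]
This is a symplectic reduction of the Lagrangian image of $H^1(X;\Q)$ in $H^1(\partial X;\Q)$. So it is Lagrangian, $H$ is a marked group, and $\Ht(H)=\Ht(U')$. Subtracting from $c$ its average under $\Z/m$ does not change $(\iota^Tc(\mu),y)$, so it is enough to consider $V$--valued classes.

Let $X_0$ be the exterior of $L_0$ in $Y_0$. A class in $H^1(X_0;V)$ which vanishes on all meridians and longitudes comes from the groups $H^1(\pi_1S_i\times\langle\tau_i\rangle;V)$. These are zero, because $\tau_i$ is central and $\tau_i-1$ is invertible on $V$. So $H^1(X_0;V)$ injects into the cohomology of the boundary tori. Its image in $H^1(\partial X_0;V)$ is Lagrangian, and hence it surjects onto $H^1(\partial Y_0;V)$.

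Fix a cell structure on $X_0$ extending that of $\partial Y_0$. Let $\mc E$ be the space of triples $(c,w,y)$, where $c$ is a $V$--valued cocycle on $X_0$, $w=\iota^Tc(\mu)$ and $c(\lambda)=\iota y$. It is defined by $O(|G|)$ equations of bounded norm and $O(|G|/m)$ equations of norm $\sqrt m$. So $\Ht(\mc E)\le e^{C|G|}$.

We claim that $U_\ell$ is the set of restrictions $c|_{\partial Y_0}$ of triples in $\mc E$ with $(w,y)\in U'$. By the surjectivity above, every cocycle on $Z_\ell$ extends over $X_0$, which gives one inclusion. Conversely, if $(w,y)\in U'$ then $c$ agrees on all meridians and longitudes with a $V$--valued class on $Z_\ell\cup X_0$. By the injectivity above they agree in $H^1(X_0;V)$, so $c|_{\partial Y_0}$ extends over $Z_\ell$.

By \cref{l:heights}, the claim gives $\Ht(U_\ell)\le\Ht(\mc E)\Ht(U')$.
\end{proof}

\subsection{Matrices from permutations}

\begin{lemma}\label{l:program}
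For each positive integer $c$ there is an admissible $Y$, independent of $\ell$ and $G$, so that $N_\ell=Z_\ell\cup Y$ has the following property. For every $K\ge1$ and every even $c$--sparse matrix $E$, the group
\[ \bigl(H^K\oplus\Z^{ckK}\bigr)[E] \]
is a direct factor of $H_1(N')$ for a connected cover $N'\to N_\ell$ of degree $K|G|$. Here $\Z^{ckK}$ is a sum of free ports.
\end{lemma}
\begin{proof}
Add $ca$ split unknots to $L_0$ to get a link $L_1$. To \emph{clasp} two components, take a new copy of $S^3$ containing a Hopf link, and form connected sums of pairs between its two components and the given ones. For each ordered pair of components of $L_1$, equal or not, perform $4c$ positive and $4c$ negative clasps. Then sum with one more $S^1\times S^2$, and let $Y$ be the result of $0$--surgery on the resulting link. The components are null-homologous and have their Seifert framings, so $Y$ is admissible.

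Take $K$ copies of the $G$--cover of $Z_\ell\cup Y_0$. For each clasp choose any bijection between the lifts of its two components, and clasp the lifts accordingly. Use a cyclic permutation of all the sheets for the last $S^1\times S^2$. After surgery we have a connected cover $N'$ of degree $K|G|$.

A clasp glues a copy of $T^2\times I$ to the link exterior along two meridional annuli. This changes $H_1$ at most by a free factor, and adds $\pm$ the meridian of each of the two components to the longitude of the other. So, up to a free factor, $H_1(N')$ is obtained from the homology of the exterior of the lifts of $L_1$ by imposing $\lambda=(F+F^T)\mu$. Here $F$ has one block for each ordered pair of components of $L_1$. Each block is an arbitrary sum of $4c$ permutation matrices minus another such sum.

Every square integer matrix whose rows and columns have sum zero, and absolute sum at most $4c$, is such a block. Indeed, its positive and negative parts have the same row and column sums. Add one nonnegative matrix to both to make all these sums $4c$, and apply K\"onig's theorem.

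Define $\iota$ for $L_1$ as we did for $L_0$. The unknots contribute $ckK$ free ports and a free factor. Write $E=E_1+E_1^T$ with $E_1$ triangular, and take $F=\iota E_1\iota^T$. Its blocks are of the kind just described, and $F+F^T=\iota E\iota^T$.
\end{proof}

\section{Choosing the matrix}\label{s:alg}

The result of this section is purely algebraic. It converts height into prescribed torsion, with a bounded loss for each port.

\begin{proposition}\label{p:alg}
There is an absolute constant $c_1\in\mathbb N$ with the following property. Let $H$ be a marked group with $k$ ports, and let $0<h<\log\Ht(H)-k\log5$. For all sufficiently large primes $K$, and all integers $1\le q\le e^{Kh}$, there is an even $c_1$--sparse matrix $E$ so that $\Z/q$ is a direct factor of $(H^K\oplus\Z^{c_1kK})[E]$.
\end{proposition}
\begin{proof}
Implied constants may depend on $H$ and $h$, but not on $K$ or $q$.

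\medskip\noindent\textbf{Step 1: a large group with few generators.}
Let the columns of $\binom{\ms P}{\ms Q}$ be a basis of $\Lambda\cap\Z^{2k}$, and put
\[ p(x_1,\dots,x_k)=\det(\ms P+\diag(x)\ms Q). \]
This is affine in each variable. Since $\ms P^T\ms Q$ is symmetric, $|p(i,\dots,i)|=\Ht(H)$. Over any field, a Lagrangian is transverse to some coordinate Lagrangian, so $p$ is nonzero modulo every prime. Choose $e_j\in\{0,2\}$ with $p(e_1+2,\dots,e_k+2)\ne0$.

By Jensen's formula, the logarithmic Mahler measure of $a+b(e_j+t+t^{-1})$ is at least $\log\max(|b|,|a+be_j|/2)$, and so at least $\log|a+bi|-\log5$. Applying this one variable at a time shows that the Mahler measure of $p\bigl((e_j+t_j+t_j^{-1})_j\bigr)$ exceeds $h$. By Lawton's theorem \cite{Law}, so does that of
\[ \Delta(t)=p\bigl((e_j+t^{d_j}+t^{-d_j})_j\bigr), \]
where $d_j=d^{\,j}$ for a large integer $d$. This substitution keeps distinct monomials distinct, so $\Delta$ is nonzero modulo every prime. Also $\Delta(1)\ne0$.

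Now let $t$ be the cyclic shift of the $K$ copies of $H$, and let $\ms P,\ms Q$ act on each copy. Put
\[ E_0=\diag(e_j+t^{d_j}+t^{-d_j}),\qquad \ms A=\ms P+E_0\ms Q,\qquad J=\Z^{kK}/\ms A\Z^{kK}. \]
For large primes $K$ we have $|J|=\prod_{\omega^K=1}|\Delta(\omega)|\ge e^{Kh}$, since the growth rate of this product is the Mahler measure \cite[Chapter 1]{EW}. Modulo a prime $l$, the group $J$ is a quotient of the cokernel of $\ms A$ over $\mathbb F_l[t^{\pm1}]$. So $d(J)$ is at most the breadth of $\Delta$.

The matrix $\ms b=\ms Q\ms A^{-1}$ is symmetric, and defines a $\Q/\Z$--valued form on $J$. This form is nondegenerate: if $y$ and $\ms by$ are integral and $u=\ms A^{-1}y$, then $\ms Qu$ and $\ms Pu$ are integral, and hence so is $u$.

\medskip\noindent\textbf{Step 2: borders.}
A \emph{border} is a pair $(\ms V,\ms C)$, where $\ms V$ is an integer $kK\times r$ matrix and $\ms C$ is an even $r\times r$ matrix. Its group and its Schur complement are
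\[ \mc G=(H^K\oplus\Z^r)\begin{bmatrix}E_0&\ms V\\ \ms V^T&\ms C\end{bmatrix},\qquad \ms B=\ms C-\ms V^T\ms b\ms V. \]
If $\nu$ is the basis of $\Z^r$, the relators of $\mc G$ are $\lambda-E_0\mu-\ms V\nu$ and $\ms V^T\mu+\ms C\nu$.

Two moves preserve $\mc G$. The first is a change of basis $g\in GL_r(\Z)$, which replaces $\ms B$ by $g^T\ms Bg$.

For the second, choose an even $e>0$ so that every $(\alpha,\beta)\in e(\Lambda\cap\Z^{2k})$ satisfies $\alpha^T\mu+\beta^T\lambda=0$, and so that $\mu\mapsto\beta$, $\lambda\mapsto-\alpha$ extends to a homomorphism $H\to\Z$. This is possible because $\Lambda$ is isotropic and $H$ is finitely generated. Given a $kK\times r$ matrix $\ms U$ with entries in $e\Z$, put $\alpha=\ms{PU}$, $\beta=\ms{QU}$ and
\[ \ms V'=\ms V+\ms{AU},\qquad \ms C'=\ms C+\ms V^T\beta+\beta^T\ms V'. \]
Then $(\ms V',\ms C')$ is a border with the same Schur complement.

There is an automorphism of $H^K\oplus\Z^r$ which fixes $\nu$ and sends $\mu\mapsto\mu+\beta\nu$ and $\lambda\mapsto\lambda-\alpha\nu$. It takes the first relators to $\lambda-E_0\mu-\ms V'\nu$. Since $\alpha^T\mu=-\beta^T\lambda$, it takes the second relators to
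\[ (\ms V'^T\mu+\ms C'\nu)+\beta^T(\lambda-E_0\mu-\ms V'\nu). \]
So the group is unchanged.

\medskip\noindent\textbf{Step 3: a border with small entries.}
Apply \cref{l:Nik} to $(J,-\ms b)$. A basis of $\mc L^*$ has a Gram matrix $\ms B_0$ of bounded size, with $|\det\ms B_0|=1/|J|$. Lift the images of this basis in $J$ to the columns of an integer matrix $\ms V_0$. Then $\ms C_0=\ms B_0+\ms V_0^T\ms b\ms V_0$ is integral. Let $q'=q$ if $q$ is even, and $q'=2q$ otherwise. Consider the border
\[ \ms V=(2\ms V_0\mid0),\qquad \ms C=4\ms C_0\oplus(q')\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix}^{\oplus2}. \]
Its group has $\Z/q'$, and hence $\Z/q$, as a direct factor. Its size $r\ge5$ is bounded. Its Schur complement is nondegenerate and indefinite, and has determinant $O(q/|J|)=O(1)$.

By \cref{l:reduce} and the first move, we make the entries of $\ms B$ bounded. Write $\ms V=\ms A\Xi$ with $\Xi$ rational. By the second move, we put the entries of $\Xi$ in $[0,e)$. The rows of $\ms A$ and $\ms Q$ have bounded absolute sums. So now $\ms V$ has bounded entries, and $\ms C=\ms B+\ms V^T\ms Q\Xi$ has entries $O(K)$.

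\medskip\noindent\textbf{Step 4: making the matrix sparse.}
The bordered matrix is the Hessian of the integer quadratic form
\[ \tfrac12x^TE_0x+x^T\ms Vy+\tfrac12y^T\ms Cy. \]
We use two familiar devices from circuit complexity: a lookup table, and auxiliary variables for intermediate results.

The rows of $\ms V$ take boundedly many values. So $O(1)$ additions and subtractions compute all the coordinates of $\ms Vy$. By repeated doubling, $O(\log K)$ more compute the multiples of the $y_j$ needed in the last term. The form is then a signed sum of at most $3kK+O(1)$ products of two computed quantities. Insert copying instructions so that no quantity is used more than three times. For large $K$, the number of instructions is at most an absolute constant times $kK$.

For each instruction $z=l$, where $l$ is a copy, sum or difference of earlier quantities, add two free ports $z,z^*$. Treat $z$ as a variable in the products, and add the term $z^*(z-l)$ to the form. Let $E$ be the Hessian of the new form. It is even, and its absolute row sums are bounded by an absolute constant.

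The relators of the ports $z^*$ eliminate the generators $\mu_z$, in order. The relators of the ports $z$ eliminate the generators $\mu_{z^*}$, in reverse order. By the chain rule, the relators which remain are those of $\mc G$. Unused free ports add only a free factor. This proves the proposition.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of \cref{t:main}]
Fix a small $\epsilon>0$, and replace $M$ by the cover given by \cref{p:slab}. Let $Y$ be given by \cref{l:program} with $c=c_1$, and let $\widehat Y$ be given by \cref{p:dom}. Neither depends on $\ell$.

The closed connected manifold $\widehat N_\ell=Z_\ell\cup\widehat Y$ immerses in $M$, so it is a finite cover. It has a degree one map to $N_\ell$, and
\[ \vol(\widehat N_\ell)=6\pi\ell v+\vol(\widehat Y). \]
By \cref{p:slab} and \cref{l:record}, and since $k\le a|G|$, there is for each large $\ell$ a group $G$ for which \cref{p:alg} applies to $H$ with
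\[ h=|G|\bigl((1-\epsilon)\ell v-C'\bigr), \]
where $C'$ does not depend on $\ell$. Fix $\ell$ so large that $|G|\vol(\widehat N_\ell)\le6\pi h/(1-2\epsilon)$, and fix the corresponding $G$.

Write $A=\bigoplus_{j=1}^{d(A)}\Z/q_j$. Ratios of consecutive primes tend to $1$. So there is a constant $K_0$, independent of $A$, for which we can choose primes $K_j$, large enough for \cref{p:alg}, with
\[ \frac{\log q_j}h\le K_j\le(1+\epsilon)\frac{\log q_j}h+K_0. \]
Let $E$ be the direct sum of the resulting matrices, and let $K=\sum K_j$. By \cref{l:program}, $A$ is a direct factor of $H_1(N')$ for a connected cover $N'\to N_\ell$ of degree $K|G|$.

Let $M'\to\widehat N_\ell$ be the pullback of this cover. It is connected, because degree one maps are $\pi_1$--surjective. It has a degree one map to $N'$, so by Poincar\'e duality $H_1(N')$ is a direct factor of $H_1(M')$. Finally,
\[ \vol(M')=K|G|\vol(\widehat N_\ell)\le6\pi\,\frac{1+\epsilon}{1-2\epsilon}\,\log|A|+\frac{6\pi hK_0}{1-2\epsilon}\,d(A). \]
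Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of \cref{t:tower}]
Let $M^{(j)}$ be a finite cover of $M$ with injectivity radius at least $j$, and let $C_j$ be the constant of \cref{t:main} for $M^{(j)}$ and $\epsilon=1/j$. Let $j(i)\to\infty$ so slowly that $C_{j(i)}d(A_i)/\log|A_i|\to0$. We get covers $M_i\to M^{(j(i))}$ with $A_i$ as a direct factor in homology and $\vol(M_i)\le(6\pi+o(1))\log|A_i|$. Both limits now follow from \eqref{e:Le}.

To get a tower, apply \cref{t:main} at the $j$th stage to a common cover of $M^{(j)}$ and the previous manifold, with $\epsilon=1/j$. Choose the next group $A_i$ so far along the sequence that $C\,d(A_i)\le\frac1j\log|A_i|$.
\end{proof}

\begin{proof}[Proof of \cref{c:high}]
The manifold $N$ contains an immersed closed totally geodesic $3$--manifold $M$. By \cite{BHW}, after replacing $M$ by a finite cover, a finite-index subgroup of $\pi_1N$ retracts onto $\pi_1M$. Since $d(A)\le\log_2|A|$, \cref{t:main} gives a subgroup of index $O(\log|A|)$ in $\pi_1M$ with $A$ as a direct factor of its abelianization. Its preimage retracts onto it, which proves the upper bound.

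For the lower bound, the homology of a cover of degree $d$ is computed from a boundary matrix with $O(d)$ columns of bounded norm. By Hadamard's inequality, its torsion has order $e^{O(d)}$.
\end{proof}

\end{document}
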